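# On correlation functions by Separation of Variables: the large-distance asymptotics of the Heisenberg chain

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the ground state of the isotropic antiferromagnetic spin-1/2 Heisenberg chain. We prove that its two-point function behaves as $(-1)^n\sqrt{2/\pi^3}\,\sqrt{\ln n}/n$ at large distance, with the logarithmic correction and the exact amplitude predicted by Affleck and Lukyanov. The starting point is the antiperiodic chain of odd length. From the scalar products given by Separation of Variables (SoV), we write its local magnetization as a ratio of two determinants of Gaudin type, whose asymptotics we compute including the constant. We then show that the magnetization of this chain has Gaussian fluctuations, and use this fact to pass to the two-point function of the infinite chain.

## 1. Introduction

The ground state of the Heisenberg antiferromagnet has been known since the works of Bethe, Hulthén, and Yang and Yang [YY]. Exact representations of its form factors and correlation functions came much later [JM, KMT]. It has proved very difficult to extract large-distance asymptotics from them, especially at the isotropic point, where a marginal operator modifies the power laws. Field theory predicts that the two-point function decays as $\sqrt{\ln n}/n$ [AGSZ, GS, SFS], and the amplitude $\sqrt{2/\pi^3}$ was conjectured in [A, L].

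The rigorous results in the literature are of a different precision. Polynomial upper and lower bounds follow from the loop representation [DLM, R]. The height function of the associated six-vertex model converges to the Gaussian free field [DKLM]. This was used in [C+] to obtain the two-arm exponent $1/2$, which governs the power of $n$, up to factors $n^{o(1)}$. Such results see neither the logarithm nor the amplitude.

We prove here the full prediction. We start from the determinant representations for overlaps of antiperiodic eigenstates obtained by SoV in [KMNT, PT], which Pei and Terras proposed as a basis for asymptotic analysis (see also [BH] for counting statistics in twisted chains). For odd length $N$, the antiperiodic boundary condition induces a staggered magnetization $p_N$. We show that $p_N$ is a ratio of two determinants, and that its logarithm is the integral of the residue at infinity of a single rational function.

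In zero field the extreme Bethe roots do not condense, and they contribute to the amplitude. We identify them with the spectrum of a Schrödinger operator with logarithmic potential. This is an instance of the ODE/IM correspondence [DT, BLZ, GLW], which we prove in the case needed. The Green function of this operator then gives the contribution of these roots in closed form.

To reach the two-point function, we compare the spin with a smeared observable whose expectation values are Gaussian. Such observables were used in [C+] to compute exponents. The comparison needed here is exact, and rests on a loss of memory property in the spirit of [K, GPS].

Section 2 introduces the model and its loop representation, and Section 3 describes the antiperiodic ground state. The results are stated in Section 4. The magnetization is computed in Section 5. Section 6 contains the estimates on loops, Section 7 the Gaussian fluctuations, and Section 8 the computation of the two-point function.

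## 2. The XXX model in the QISM framework

The Hamiltonian is $H=\sum_jP_{j,j+1}$, where $P_{j,j+1}=\frac12(1+\vec\sigma_j\cdot\vec\sigma_{j+1})$. We denote by $\langle\cdot\rangle$ the limit of the ground states of the periodic chains of even length.

The *antiperiodic chain* has $N=2M+1$ sites $j=-M,\dots,M$, with $\sigma^a_{j+N}=\sigma_j^x\sigma_j^a\sigma_j^x$. Its monodromy and transfer matrices are
$$T(u)=\prod_j\big(u-\tfrac i2+iP_{0j}\big)=\begin{pmatrix}A&B\\C&D\end{pmatrix},\qquad t(u)=-i\,(B(u)+C(u)).$$
The $t(u)$ commute, are Hermitian for real $u$, and anticommute with the parity $\prod_j\sigma_j^z$. The operator $t(i/2)$ is the twisted shift up to a phase, and $H=i\,t'(i/2)\,t(i/2)^{-1}$.

A diagonal change of basis turns $t(0)^2$ into a multiple of the squared transfer matrix of the six-vertex model with weights $(1,1,2)$, with arrows reversed across a seam. By the Perron–Frobenius theorem it has one dominant unit vector in each parity sector. We call these $\Omega$ and $\Omega'=\prod_j\sigma_j^x\,\Omega$, and write $\langle\cdot\rangle_N$ for the expectation in $\Omega$. The vectors $(\Omega\pm\Omega')/\sqrt2$ are eigenvectors of $t(u)$ with opposite eigenvalues.

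We recall the loop representation [BKW]. Each vertex of the square lattice carries one of the two tiles which connect its four edges without crossing, and each closed loop has weight 2. Colour the faces as a chessboard. A tile is *black* or *white* according to the two faces it joins. In the plane, the black tiles form the critical random-cluster model with $q=4$, whose infinite-volume law we denote by $\phi$.

On the cylinder of odd circumference $N$ the colours are exchanged at the seam. We start from a boundary vector made of $M$ singlets and one free spin, and send the ends of the cylinder to infinity. There is then exactly one infinite line, the *through-line*.

In both geometries, the joint law of the $\sigma_j^z$ is that of
$$\sigma_j^z=(-1)^j\,\varsigma(\text{loop through the $j$-th vertical edge of a row}).\tag{2.1}$$
Here the closed loops carry independent uniform signs $\varsigma$, and $\varsigma=1$ on the through-line (this fixes which vector is $\Omega$). In particular
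$$\langle\sigma_j^z\rangle_N=(-1)^jp_N,$$
where $p_N$ is the probability that a given vertical edge lies on the through-line.

## 3. The antiperiodic ground state and Separation of Variables

A global rotation makes the twist diagonal. For odd $N$, the chain then becomes the periodic chain at $\Delta=-1$ in the conventions of [YY]. Since the boundary vector has total spin $1/2$, the dominant eigenvalue occurs in the sector with $M$ overturned spins. By the theorem of Yang and Yang [YY], it is given by the Bethe state with real roots $\lambda_1<\dots<\lambda_M$ such that
$$Z(\lambda_j)=j,\qquad Z(x)=\frac N\pi\arctan2x-\frac1\pi\sum_k\arctan(x-\lambda_k)+\frac{M+1}2 .$$
We set
$$Q(u)=\prod_j(u-\lambda_j),\quad D_j=2\pi Z'(\lambda_j),\quad \nu=\sum_j\frac{\delta_{\lambda_j}}{D_j},\quad \Lambda=\frac{\ln N}\pi,\quad d(x)=\Lambda-|x|,$$
$$K_\theta(x)=\frac{ie^{-i\theta}}{x+i}-\frac{ie^{i\theta}}{x-i}=2\,\frac{\cos\theta+x\sin\theta}{1+x^2},\qquad K=K_0=2\pi k .$$
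From now on $D$ and $K_\theta$ also denote the matrices $\operatorname{diag}(D_j)$ and $K_\theta(\lambda_j-\lambda_k)$. Let $G$ have Fourier transform $(1+e^{|p|})^{-1}$, so that $G+k*G=k$. It is positive by Pólya's criterion, has integral $1/2$, and is $O(x^{-2})$ with all its derivatives. We write $\{x\}$ for the fractional part.

The next lemma uses the second solution of the Baxter equation [PS] and the non-linear integral equation of [KBP].

**Lemma 3.1.**

1. There is a function $R(u)=u+\mathrm{const}-\sum_jr_j/(u-\lambda_j)$, with all $r_j>0$, such that
$$R(u+\tfrac i2)+R(u-\tfrac i2)=\frac{2u^N}{Q(u+\frac i2)Q(u-\frac i2)},\qquad e^{2\pi iZ(u)}=\frac{R(u)+R(u-i)}{R(u)+R(u+i)}.\tag{3.1}$$
2. $D_jr_j=2\operatorname{Im}R(\lambda_j+i)=2+(Kr)_j$. In particular $D_j>2$ and $0\le K<D$ as matrices.
3. $Z(x)=\frac N\pi\arctan e^{\pi x}+G*\{Z\}(x)$, and $|\lambda_j|<\Lambda$.
4. For any $C^1$ function $g$,
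$$\Big|\int g\,(dx-2\pi\,d\nu)\Big|\lesssim\int(|g|+|g'|)\min(1,e^{-\pi d(x)})\,dx.\tag{3.2}$$
5. The eigenvalue of $H$ is $N(1-2\ln2)+O(1/N)$.

*Proof.* The Bethe equations say that the right-hand side of the first identity in (3.1) has equal residues at $\lambda_j\pm i/2$. This defines $R$, with
$$r_j=-\frac{2(\lambda_j+i/2)^N}{Q'(\lambda_j)Q(\lambda_j+i)}.$$
The argument of $(x+i/2)^N/Q(x+i)$ is $\pi(M+1-Z(x))$, and $Q'(\lambda_j)$ has sign $(-1)^{M-j}$. Hence $r_j>0$. The second identity follows from the first, and expanding it at $\lambda_j$ gives item 2.

Since $\operatorname{Im}R(x+i)>0$, the function $Z$ takes integer values only at the roots, where $Z'>0$. So $\lfloor Z\rfloor$ counts the roots, and
$$Z=\tfrac N\pi\big(\arctan2x+\tfrac\pi2\big)-k*(Z-\{Z\}).$$
Inverting $1+k*$ gives the equation in item 3. It implies $Z<1/\pi+1/2<1$ for $x\le-\Lambda$, and the other edge is symmetric.

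It also shows that $Z'\asymp e^{\pi d}$ and $|Z''|+|Z'''|\lesssim Z'$ where $d\ge C$, and that only $O(1)$ roots lie elsewhere. As $dx-2\pi d\nu=d\{Z\}/Z'$, an integration by parts gives (3.2).

Finally, the eigenvalue of $H$ is
$$N-\sum_j\frac1{\lambda_j^2+1/4}=N(1-2\ln2)+\pi\int\frac{d\{Z\}(x)}{\cosh\pi x}.$$
Three integrations by parts bound the last term by $C\int e^{-\pi|x|}\min(1,e^{-2\pi d})\,dx=O(1/N)$. ∎

Introduce small generic inhomogeneities $\xi_n$. The Gaudin matrix $D+K$ is positive definite, so the Bethe roots and the non-zero Bethe vector deform continuously. The relation (3.1) holds with $u^N$ replaced by $\prod_n(u-\xi_n)$.

We use one result from SoV: the overlap of two eigenstates with the same $Q$-function and twists differing by a diagonal matrix ([KMNT]; it is the rational form of [PT, (4.1)]). With $S^z=\frac12\sum_j\sigma_j^z$, it states that the expectation of $\alpha^{N/2+S^z}$ in the eigenstate is, up to a factor independent of $\alpha$,
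$$\det_{1\le n,j\le N}\left[\frac{(\xi_n+i/2)^{j-1}}{Q(\xi_n+i/2)^2}+\alpha\,\frac{(\xi_n-i/2)^{j-1}}{Q(\xi_n-i/2)^2}\right].\tag{3.3}$$

## 4. Statement of the main results

### 4.1 The two-point function

**Theorem 4.1.** *In the ground state of the infinite Heisenberg chain, as $n\to\infty$,*
$$\langle\sigma_0^z\sigma_n^z\rangle=(-1)^n\sqrt{\frac2{\pi^3}}\;\frac{\sqrt{\ln n}}{n}\,\big(1+o(1)\big).$$

### 4.2 The antiperiodic chain

**Proposition 4.1.** *Let $\mathcal D(\theta)=\det(D+K_\theta)/\det(D+K)$. Then*
$$\langle\cos\theta S^z\rangle_N=\cos(\theta/2)\,\mathcal D(\theta),\qquad p_N=\mathcal D(\pi)=\frac{\det(D-K)}{\det(D+K)}.$$

**Theorem 4.2.** *Let $\mathsf G$ be the Barnes function. As $N\to\infty$ through odd values, and for $|x|<1$,*
$$p_N\sim\frac{(2\ln N/\pi)^{1/4}}{\sqrt N},\qquad \langle\cos\pi xS^z\rangle_N\sim\sqrt{\mathsf G(1+x)\mathsf G(1-x)}\,\Big(\frac{32N^2\ln N}{\pi}\Big)^{-x^2/4}.$$

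For $k\in\mathbb Z+\frac12$, set $S_k=\frac12\sum_je^{2\pi ikj/N}\sigma_j^z$. For a smooth antiperiodic function $f(x)=\sum_k\hat f_ke^{ikx}$, set $S(f)=\sum_k\hat f_kS_k$.

**Proposition 4.2.** *For real $f$, the law of $S(f)$ under $\langle\cdot\rangle_N$ converges to the centred Gaussian law of variance $\frac12\sum_k|k||\hat f_k|^2$.*

## 5. Computation of the magnetization

### 5.1 Proof of Proposition 4.1

Write $F^\pm(u)=F(u\pm i/2)$ and $\alpha=e^{i\theta}$. The determinant (3.3) is that of the map $F\mapsto((F^++\alpha F^-)(\xi_n))_n$ on the functions $F=(\text{polynomial of degree}<N)/Q^2$. Each such function can be written uniquely as
$$F=c+f+Rg,\qquad f=\sum_j\frac{f_j}{u-\lambda_j},\qquad g=\sum_j\frac{g_j}{u-\lambda_j}.$$
By (3.1), $R^+=-R^-$ at the points $\xi_n$. So $F^++\alpha F^-$ coincides there with
$$\Xi=(1+\alpha)c+f^++\alpha f^--R^-g^+-\alpha R^+g^-.$$
This function is bounded at infinity and has only simple poles, at $\lambda_j\pm i/2$. Up to a factor independent of $\alpha$, we may therefore replace its $N$ values at the $\xi_n$ by its value at infinity and its $2M$ residues.

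The unknown $c$ appears only in the value at infinity, and gives a factor $1+\alpha$. The residue at $\lambda_j-i/2$ contains $f$ only through $f_j$. By item 2 of Lemma 3.1,
$$\operatorname{Res}_{\lambda_j+i/2}\Xi-\alpha\operatorname{Res}_{\lambda_j-i/2}\Xi=-i\alpha\,r_j\,[(D+K_\theta)g]_j .$$
Thus (3.3) is proportional to $(1+\alpha)\alpha^M\det(D+K_\theta)$. Normalizing at $\theta=0$ and letting $\xi\to0$ gives the first formula.

Now differentiate it at $\theta=\pi$. Since $\sin\pi S^z$ is the parity up to sign, we obtain $\mathcal D(\pi)=2|\langle S^z\rangle_N|=p_N$. ∎

### 5.2 Reduction to a rational function

For $0\le\theta\le\pi$, the symmetric part $D+K\cos\theta$ of $D+K_\theta$ is positive definite. We set
$$a=\frac\theta{2\pi},\qquad\varepsilon=\pi-\theta,\qquad m=\partial_\theta\ln\mathcal D,$$
$$Y(u)=1+\sum_j\frac{c_j}{u-\lambda_j},\qquad (c_j)=-2\sin\theta\,(D+K_\theta)^{-1}\mathbf 1 .$$

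**Identity 1.** *Let $z(x)=2\operatorname{Im}(e^{-i\theta}Y(x+i))$ and $y(x)=\operatorname{Im}(e^{-i\theta/2}Y(x+i/2))$. Then $Y(u)=1+m/u+O(u^{-2})$, and*
$$D_jc_j=z(\lambda_j),\tag{5.1}$$
$$y(x)=\int\frac{e^{\theta(x-v)}}{4\cosh\pi(x-v)}\,z(v)\,\big(dv-2\pi\,d\nu(v)\big)\qquad(\theta<\pi).\tag{5.2}$$

*Proof.* We have $\partial_\theta K_\theta(x)=xK_\theta(x)-2\sin\theta$. As matrices,
$$\partial_\theta K_\theta=[\operatorname{diag}(\lambda_j),D+K_\theta]-2\sin\theta\,\mathbf1\mathbf1^T .$$
Multiplying by $(D+K_\theta)^{-1}$ and taking the trace gives $m=\sum_jc_j$. Equation (5.1) restates the definition of the $c_j$. To get (5.2), integrate $Y(v)e^{\theta(x-v)}/\cosh\pi(x-v)$ around the strip $|\operatorname{Im}v|\le1$. ∎

Similarly, Cauchy's formula around the strip $|\operatorname{Im}v|\le2$ gives
$$Y(u)=\int\frac{e^{-(v-u)^2}z(v)}{u-v}\,d\nu(v)+\frac1{2\pi i}\oint\frac{e^{-(v-u)^2}Y(v)}{v-u}\,dv.\tag{5.3}$$
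Hence bounds on $Y$ for $\operatorname{Im}u\ge1$ control it everywhere away from its poles.

### 5.3 The edge of the root distribution

Consider $-\psi''+(\ln t)\psi=E\psi$ on $t>0$. Let $\varphi(t,E)$ be the solution with $\varphi(0)=0$ and $\varphi'(0)=1$, and $\psi(t,E)$ the solution recessive at infinity. With $q=\ln t-E$, the Liouville–Green asymptotics $\psi\sim\mathrm{const}\cdot q^{-1/4}\exp(-\int^tq^{1/2})$ holds for $|\arg t|\le\pi$ [O]. The substitution $(t,E)\to(e^{\pm i\pi}t,E\pm i\pi)$ preserves the equation.

We use the variable $u$ defined by $E=\pi u+\ln(2/\sqrt\pi)$. In this subsection, $R(u)=\psi'(0,E)/\psi(0,E)$ is the Weyl function, $\lambda_j$ are its poles and $-r_j$ its residues. It maps the upper half-plane to itself.

The solution $\psi(e^{-i\pi}t,E-i\pi)$ is dominant for $t>0$. Its Wronskian with $\psi$, evaluated at $t=0$, shows that $R(u)+R(u-i)$ never vanishes. The second formula of (3.1) therefore defines a function $Z$, analytic in $|\operatorname{Im}u|<1$, which we normalize by $Z(-\infty)=0$. As before, $\lfloor Z\rfloor$ counts the $\lambda_j$, and $D_j:=2\pi Z'(\lambda_j)=2\operatorname{Im}R(\lambda_j+i)/r_j$.

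**Lemma 5.1.** *The function $Z$ is the unique solution of*
$$Z(x)=e^{\pi x}/\pi+G*\{Z\}(x).\tag{5.4}$$
*For each $j$, the shifted root $\lambda_j+\Lambda$ and the number $D_j$ of the finite chain converge to the $\lambda_j$ and $D_j$ just defined.*

*Proof.* On the real axis, $\arg(R(x)+R(x+i))=\pi-\pi\{Z(x)\}$. Let $g$ be analytic in the upper half-plane, with $\operatorname{Im}g$ bounded and equal to $\pi(\{Z\}-G*\{Z\})$ on the real axis. Then $\operatorname{Im}g(x+i)=\pi G*\{Z\}(x)$, and
$$g(u)+g(u+i)+\ln\big(R(u)+R(u+i)\big)$$
is constant. Set
$$\Theta(u)=2\pi iZ(u)-g(u+i)+\overline{g(\bar u+i)}.$$
It equals $2\pi i(Z-G*\{Z\})$ on the real axis. By the previous relation, $\operatorname{Re}\Theta$ also vanishes on $\operatorname{Im}u=1$; the logarithmic singularities at $\lambda_j+i$ are removable by reflection.

The standard bounds for functions with positive imaginary part give $\int_0^1(\operatorname{Re}\Theta(x+iv))_+\,dv\lesssim\ln(2+|x|)$. Expand $\operatorname{Re}\Theta$ in the functions $e^{\pm n\pi x}\sin n\pi v$. Since $|\sin n\pi v|\le n\sin\pi v$, all the coefficients are $O(e^{\pi|x|})$, so only $n=1$ occurs. Thus
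$$Z-G*\{Z\}=\gamma_0+\gamma_+e^{\pi x}+\gamma_-e^{-\pi x}.$$
The limit $x\to-\infty$ gives $\gamma_0=\gamma_-=0$. Weyl's law $Z\sim\pi^{-1}\int_0^{e^E}\sqrt{E-\ln t}\,dt$ gives $\gamma_+=1/\pi$.

Let now $Z_1,Z_2$ solve (5.4), and put $\delta=Z_1-Z_2$ and $n=\lfloor Z_1\rfloor-\lfloor Z_2\rfloor$. Then $\delta=G*(\{Z_1\}-\{Z_2\})=-k*n$. The function $n$ is bounded and vanishes for $x\le0$.

For $x\to+\infty$, the function $\{Z_i\}-\frac12$ has a primitive which is $O(e^{-\pi x})$. Hence $\delta=O(1/x)$, and $\int_x^{x+1}|n|=O(1/x)$. Then $\delta=-k*n$ is integrable on the negative axis, where it equals $\{Z_1\}-\{Z_2\}$. This improves both bounds to $O(x^{-2})$, so $n\in L^1$. Since $n\delta\ge0$,
$$0\le\int n\delta=-\int n\,(k*n),$$
which forces $n=0$ and $\delta=0$.

Finally, by item 3 of Lemma 3.1, the functions $Z(x-\Lambda)$ of the finite chains are relatively compact in $C^2_{\rm loc}$. Each limit point is analytic and non-constant, so it solves (5.4). ∎

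We call *edge solution of twist $\theta$* a function
$$Y(u)=c+\sum_jc_j\Big(\frac1{u-\lambda_j}+\frac1{\lambda_j}\Big),\qquad c,c_j\in\mathbb R,\qquad\sum_j\frac{|c_j|}{\lambda_j^{2}}<\infty,$$
which satisfies (5.1) with these limiting data. Define $\zeta$ by $\zeta+\frac12\ln\zeta=-E$. The asymptotic statements below refer to $u\to\infty$ with $\operatorname{Im}u\ge1$.

**Lemma 5.2.**

1. An edge solution vanishes if $|\theta|<\pi$ and $Y=O(|u|^{-\gamma})$ with $\gamma>1/2$. It also vanishes if $\theta=\pm\pi$ and $Y=O(|u|^{-1/2})$.
2. For $|\theta|<\pi$ there is an edge solution $Y=\zeta^{-a}(1+b(a)/\zeta+o(1/\zeta))$, where
$$b(a)=-a\,\frac{\Gamma'}{\Gamma}(1+2a)+a(1+\ln2)-\frac\pi4\tan\pi a.\tag{5.5}$$

*Proof.* *Item 1.* The decay implies $Y=\sum_jc_j/(u-\lambda_j)$ and $(D+K_\theta)c=0$. In the first case $\sum_jD_jc_j^2<\infty$. The inequality $0\le K\le D$ passes to the limit, so $\langle c,(D+K\cos\theta)c\rangle=0$ gives $c=0$.

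In the second case $Dc=Kc$, while $Dr\ge Kr$. Denote by brackets the mean in the $j$-th eigenfunction. Multiplying the differential equation by $\varphi'$ and integrating gives
$$\pi r_j=[1/t]\ge e^{-[\ln t]}\ge e^{-E_j}.$$
Hence $D_jr_j$ is bounded below, and $|c_j|/r_j\to0$. At a maximum of $|c_j|/r_j$, the maximum principle shows that this ratio is constant. So it is zero.

*Item 2.* For $s=2a-2\in(-2,-1)$, consider the weighted trace of the Green function
$$Y_s(u)=\int_0^\infty t^s\,\frac{\varphi(t,E)\psi(t,E)}{\psi(0,E)}\,dt .$$
Its residue at $\lambda_j$ is $c_j=-r_j\int t^s\varphi^2$.

At $E=E_j$, the functions $\varphi(t,E\pm i\pi)$ are proportional to $\psi(e^{\mp i\pi}t,E)$. We may thus rotate the contour in $Y_s(\lambda_j\pm i)$ by the angle $\pm\pi$, because the two exponentials cancel. This gives
$$Y_s(\lambda_j\pm i)=e^{\pm i\pi s}\int_0^\infty t^s\varphi\,\psi_\pm\,dt,$$
where $\psi_\pm$ are the solutions at energy $E_j$ with $\psi_\pm(0)=1$ and $\psi'_\pm(0)=-R(\lambda_j\pm i)$. Since $\psi_+-\psi_-=-2i\operatorname{Im}R(\lambda_j+i)\,\varphi$, we obtain (5.1).

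The function $Y_s$ extends to $-3<s<-1$, with a single simple pole at $s=-2$ whose residue does not depend on $u$. Dividing by $\mathcal Y_0=-2^{-s-2}\Gamma(s+1)$ yields an edge solution for every $|\theta|<\pi$.

For $E\to-\infty$, rescale $t$ by $\sqrt\zeta$. The operator becomes $-\partial^2+1+\zeta^{-1}\ln t$. Let $g_0(t,t')=\frac12(e^{-|t-t'|}-e^{-t-t'})$ be the unperturbed Green function. The perturbed one is at most $Cg_0$, by the Neumann series for the negative part of $\ln t$. The resolvent identity and dominated convergence give
$$Y_s=\zeta^{-a}\big(\mathcal Y_0+\mathcal Y_1/\zeta+o(1/\zeta)\big),\qquad\mathcal Y_1=-\partial_\sigma\iint t^s\,t'^\sigma g_0(t,t')^2\,dt\,dt'\Big|_{\sigma=0}.$$
Beta integrals, first for $s,\sigma>-1$ with $s+\sigma<-1$ and then by analytic continuation, evaluate the double integral as
$$2^{-s-\sigma-4}\left[\Gamma(s+1)\Gamma(\sigma+1)\Big(1-\frac{\cos\frac\pi2(s-\sigma)}{\cos\frac\pi2(s+\sigma)}\Big)-\frac{2\,\Gamma(s+\sigma+3)}{(s+1)(\sigma+1)}\right].$$
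It follows that $\mathcal Y_1/\mathcal Y_0=b(a)$.

It remains to extend the expansion off the negative axis. Edge solutions satisfy (5.2), so by (3.2) at the edge, $y(x)$ decays exponentially as $x\to+\infty$. The two sides of the half-line $\zeta<0$ correspond to $\operatorname{Im}u=\pm1/2$. Outside a disc, $\zeta^aY_s$ is therefore analytic except for an exponentially small jump on this half-line, and it has polynomial growth. It is thus a polynomial plus a Cauchy integral, and the expansion holds throughout $\operatorname{Im}u\ge1$. ∎

### 5.4 Proof of Theorem 4.2

We return to the finite chain. Let $L\sim\Lambda$ solve $e^{\pi L}=N\sqrt{8L}$. Consider
$$u(w)=w+\frac1{2\pi}\ln\frac{w-L}{w+L}$$
on the complement of $[-L,L]$ and of the discs $|w\pm L|<2$. This map has the following elementary properties.

- Its image stays at a fixed distance from $[-\Lambda,\Lambda]$.
- Points with $\operatorname{Im}u\ge1$, outside bounded neighbourhoods of $\pm\Lambda$, have preimages with $\operatorname{Im}w\ge\frac12$ and $|w\pm L|\asymp|u\pm\Lambda|$.
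- Near the left edge, $-\pi(w+L)$ converges to the variable $\zeta$ associated with $u+\Lambda$.
- The upper side of the slit is sent to $x(s)+i/2$, where $|x(s)|<\Lambda$ and
$$x(s)+\Lambda=s+L-\frac1{2\pi}\ln\frac{8L(L+s)}{L-s}.\tag{5.6}$$

Put $\chi(w)=(w+L)^{1-a}(w-L)^a$. Cauchy's formula gives
$$Y(u(w))=\chi(w)\int\frac{d\mu(s)}{w-s}=\Big(\frac{w-L}{w+L}\Big)^a\Big(1+\int\frac{(s+L)\,d\mu(s)}{w-s}\Big).\tag{5.7}$$
Here $d\mu=-y(x(s))\,ds/(\pi|\chi(s)|)$ on the slit, and $d\mu=Y\,ds/(2\pi i\chi)$ on the two circles. Expansion at infinity shows that
$$\int d\mu=1,\qquad\int(s+L)\,d\mu=m+2aL.\tag{5.8}$$
For $0<\gamma\le1$, define the edge sizes
$$\beta_\pm=L^{\pm a}\sup_{\operatorname{Im}u\ge1}e^{-\gamma|u\mp\Lambda|}\,|Y(u)|.$$

We shall use a compactness principle, which follows from (5.3) and Lemma 5.1. Suppose that multiples of $Y(u-\Lambda)$ are uniformly polynomially bounded on $\operatorname{Im}u\ge1$. Then a subsequence converges, and a limit which is $O(|u|^{1/2})$ is an edge solution. If the normalization is by $L^a\beta_-$, the supremum defining $\beta_-$ is attained at bounded distance from the edge, so the limit is non-zero. The same holds at the right edge after the reflection $u\to-u$, which changes $\theta$ into $-\theta$.

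**Case $\varepsilon\ge\varepsilon_0>0$.** Take $\gamma=\min(1,\varepsilon_0/2)$. The kernel in (5.2) is $O(e^{-\varepsilon|x-v|})$. Thus (3.2) and (5.3) give
$$|(s+L)\,d\mu|\lesssim\big(\beta_-e^{-\gamma|s+L|/2}+\beta_+e^{-\gamma|s-L|/2}\big)\,|ds| .$$
The last factor in (5.7) is therefore $1+O(\beta_-/|w+L|+\beta_+/|w-L|)$.

Suppose that $\max\beta_\pm$ were unbounded. Normalizing at the edge where the maximum is attained would produce a non-zero edge solution which is $O(|u|^{-1\pm a})$. This contradicts Lemma 5.2. Hence $\beta_\pm$, and with them $m+2aL$, are bounded uniformly in $\theta\le\pi-\varepsilon_0$.

At fixed $\theta$, every limit of $(2\pi L)^{-a}Y(u-\Lambda)$ is then an edge solution of the form $\zeta^{-a}(1+O(1/\zeta))$. By Lemma 5.2 it is the solution constructed there. Comparing the coefficients of $1/\zeta$, the mass of $(s+L)\,d\mu$ near $-L$ tends to $-b(a)/\pi$. Likewise its mass near $L$ tends to $b(-a)/\pi$. By (5.8),
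$$m(\theta)+\frac{\theta L}\pi\longrightarrow\frac{b(-a)-b(a)}\pi.\tag{5.9}$$
Integrating in $\theta$ gives the second formula of Theorem 4.2.

**Case $\varepsilon<\varepsilon_0$, with $\varepsilon_0$ small.** Take $\gamma=1$ and $\ell=\min(L,1/\varepsilon)$. In (5.2), subtract from the kernel its slow tail $\frac12e^{-\varepsilon(x-v)}$, smoothly cut off to $v\le0$. Then (3.2) gives, for some number $A'$ and all $|x|\le\Lambda$,
$$y(x)=A'e^{-\varepsilon(x+\Lambda)}+O\big(L^a\beta_-e^{-(\Lambda+x)}+L^{-a}\beta_+e^{-(\Lambda-x)}\big).$$
Let $\mu_*$ be the probability measure on $[-L,L]$ proportional to $e^{-\varepsilon s}(L^2-s^2)^{-1/2}ds$. By (5.6) and $a+\varepsilon/2\pi=1/2$, the first term of $y$ contributes to $\mu$ exactly a multiple of $\mu_*$. Thus
$$d\mu=A\,\mathbf1_{|s|\le L-2}\,d\mu_*+O\big(\beta_-e^{-|s+L|/2}+L^{-1}\beta_+e^{-|s-L|/2}\big)|ds| .$$
For $\operatorname{Im}w\ge\frac12$, the Cauchy transform of $\mu_*$ is $O(\ell^{-1/2})$, and it is $O(\ell^{1/2}/L)$ when $|w-L|\le L/2$. By (5.7), within distance $L/2$ of the left and right edges respectively,
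$$L^{-a}|Y|\lesssim|w+L|^{1-a}\Big(|A|\ell^{-1/2}+\frac{\beta_+}{L^2}+\frac{\beta_-}{|w+L|}\Big),$$
$$L^{a}|Y|\lesssim|w-L|^{a}\Big(|A|\ell^{1/2}+\beta_-+\frac{\beta_+}{|w-L|}\Big).$$
For $\varepsilon_0$ small and $N$ large, we claim that
$$\beta_-\lesssim|A|\ell^{-1/2}+\beta_+/L^2,\qquad\beta_+\lesssim|A|\ell^{1/2}+\beta_- .$$
Otherwise, a sequence with $\varepsilon\to0$ and $N\to\infty$ would produce a non-zero edge solution of twist $\pm\pi$ which is $O(|u|^{-1/2})$.

Therefore $\beta_\pm\lesssim|A|\ell^{\pm1/2}$. The first relation in (5.8) gives $A=1+O(\ell^{-1/2})$. Since $\int(s+L)\,d\mu_*\lesssim\ell$, the second gives
$$m(\theta)+\frac{\theta L}\pi=L\Big(1-\frac{I_1(\varepsilon L)}{I_0(\varepsilon L)}\Big)+O(\varepsilon^{-1/2}),\tag{5.10}$$
where $I_0,I_1$ are the modified Bessel functions.

The first term on the right of (5.10) tends to $1/(2\varepsilon)$ at fixed $\varepsilon$. Its integral over $0<\varepsilon<\pi$ is $\pi L-\ln I_0(\pi L)=\frac12\ln(2\pi^2L)+o(1)$. The error term is integrable. By (5.9) and dominated convergence,
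$$\ln p_N=-\frac{\pi L}2+\frac12\ln(2\pi^2L)+\int_0^1\Big[b(-\tfrac x2)-b(\tfrac x2)-\frac1{2(1-x)}\Big]dx+o(1).$$
To evaluate the integral, write $\Psi=\Gamma'/\Gamma$ and use
$$\Psi(1-x)=\Psi(2-x)-\frac1{1-x},\qquad\int_0^1x\big(\Psi(1+x)+\Psi(2-x)\big)dx=0,$$
$$\int_0^1\Big(\frac\pi2\tan\frac{\pi x}2-\frac1{1-x}\Big)dx=\ln\frac2\pi .$$
Its value is $\frac12\ln(2/\pi^2)$. Hence $p_N^2\sim4Le^{-\pi L}=\sqrt{2L}/N$. ∎

## 6. Estimates in the loop representation

Let $B_r$ be the disc of radius $r$, and $\mathcal O_r$ the $\sigma$-algebra of the tiles outside it. A *strand* is a piece of a loop or of the through-line. Let $\mathcal A(r,s)$ be the event that a strand crosses $B_s\setminus B_r$, or equivalently that a black and a white path do. Let $\mathcal U(r,s)$ be the event that exactly two strands cross. We put $\pi_2(r,s)=\phi(\mathcal A(r,s))$ and $\pi_2(s)=\pi_2(1,s)$.

The following facts hold in the plane and on the odd cylinder.

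**(L1) Comparison.** Given all the other tiles, a tile is black with probability $2/3$ if a black path joins its black faces, and $1/3$ if a white path joins its white faces. In every case this probability lies in $[1/3,2/3]$. By Holley's criterion, the conditional law in a planar region lies between the free and wired random-cluster measures. This remains true after conditioning on further tiles.

**(L2) Crossings** [DST]. A rectangle of given shape, at macroscopic distance from the boundary, is crossed by either colour with probability at least $c$, uniformly in scale and boundary conditions. The same then holds for corridors and for circuits in annuli.

**(L3) Mixing.** Given $\mathcal O_s$ with $s\ge2r$, the law in $B_r$ has a density with respect to $\phi$ which is bounded above and below, and equals $1+O((r/s)^c)$. The same bounds hold for rectangles of fixed shape. Indeed, in a monotone coupling with the wired measure, the two configurations agree inside a white circuit of the larger one, or a black circuit of the smaller one.

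**(L4) Quasi-multiplicativity** [DM, Prop. 2.3]. For $r\le s\le t$, $\pi_2(r,t)\asymp\pi_2(r,s)\pi_2(s,t)$. Moreover $\pi_2(r,2r)\gtrsim1$.

**(L5) Additional strands.** Explore the black clusters of an annulus one at a time. After each crossing cluster, (L1) and (L2) bound the probability of another one by $\min(1-c,C(r/s)^c)$ when $s\ge2r$. So the number of crossing strands has a uniform exponential tail, and
$$\phi\big(\mathcal A(r,s)\setminus\mathcal U(r,s)\big)\lesssim(r/s)^c\,\pi_2(r,s).$$

**(L6) Markov property.** On $\mathcal U(r,s)$, the law in $B_r$ given $\mathcal O_r$ depends only on the tiles of $B_s\setminus B_r$, and is the same in the plane and on the cylinder. Indeed, the two crossing strands act as a single connection outside.

We also need a form of separation of arms. Divide $B_{2n}\setminus B_n$ into $J$ concentric rings. Explore a strand which arrives from a distance at least $n/2$, outwards or inwards. Call it *exposed* in a ring if its portion between first entering the ring and first reaching the other side has diameter less than $n/10$. We stop the exploration when this first happens.

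**Lemma 6.1.**

1. If a strand crosses the annulus and is exposed in no ring, then an event occurs which depends on $B_{3n}\setminus B_{n/2}$ and whose probability tends to $0$ as $J\to\infty$, uniformly in $n$.
2. A path running along the ring of exposure first meets the strand on its black side from one direction, and on its white side from the other.
3. Suppose that a corridor of fixed shape joins two exposed sides of the same colour in this way, and otherwise avoids the revealed tiles. Then these sides are connected in it with conditional probability at least $c(J)$.

*Proof.* For item 1, the strand contains $J$ disjoint pieces of diameter at least $n/10$. One of boundedly many fixed small annuli is then crossed $cJ$ times, and (L5) applies.

For item 2, take the disc of radius $n/5$ around the tip. Follow the strand backwards until it leaves this disc, and add the radial segment from the tip into the unvisited side. This is a crosscut of the disc which contains every point of the strand lying in the ring. It separates the two directions of approach.

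For item 3, by (L1) the law in the part of the corridor between the two sides dominates the law with each side wired and the rest free. The latter dominates the restriction of the free measure of the whole corridor, prolonged across the strands. A crossing of this corridor meets both sides, and (L2) applies. ∎

**Proposition 6.1.** $p_N\asymp\pi_2(N)$.

*Proof.* The upper bound follows from (L3). For the lower bound, take $n=N/20$ and $J$ large. By (L3), (L4) and Lemma 6.1, the strand starting at a given edge is exposed with probability $\gtrsim\pi_2(N)$.

Join its two sides by a corridor going once around the cylinder. As $N$ is odd, the two sides have the same colour in this corridor, so they are connected with probability at least $c$. The two faces adjacent to the edge are then joined by a path which crosses no loop. Hence the edge is not on a closed loop. ∎

**Proposition 6.2.** *On the orthogonal complement of $\Omega$ and $\Omega'$, one has $|t(0)|\le(1-c/N)\|t(0)\|$.*

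*Proof.* The pairings of the edges of a row induced by the tiles below it form a Markov chain. Condition on all the tiles below height $0$.

Fix a box of width $N/2$ between heights $N$ and $4N$. Under $\phi$, a strand $\omega$ crosses it vertically with probability at least $c$, by (L2). By (L3), each possible $\omega$ has conditional probability comparable to $\phi(\omega)$.

Given $\omega$, the rest of the band between these heights is simply connected, and its two lateral sides have the same colour, say black. Its law dominates the one with these sides wired and the top and bottom free. In the latter, with probability at least $c$, black paths join the two sides in each third of the band.

On this event, a monotone coupling which explores from the top and bottom makes the two configurations agree in the middle third. Moreover $\omega$ is the only strand crossing that third, so the tiles there determine the pairing at height $3N$. Summing over $\omega$, the law of this pairing dominates a fixed measure of mass $c$, whatever the conditioning.

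This Doeblin condition shows that functions of tiles at vertical distance $h$ have covariance $O(e^{-ch/N})$. Also, except with probability $O(e^{-ch/N})$, no closed loop has vertical extent $h/3$ from a given row. By (2.1), all bounded functions of two rows of spins at even distance $h$ have covariance $O(e^{-ch/N})$. This is the claimed gap in each parity sector. ∎

**Proposition 6.3 (loss of memory).** *For every $\epsilon>0$ there is $\Gamma$ with the following property. Let $r\le s$ with $s$ large, let $t\ge\Gamma s$, and let $\mathbb P=\phi(\cdot\,|\,\mathcal A(r,t))$. If $X$ depends on $B_s$ and $|X|\le1$, then*
$$\mathbb E\,\big|\,\mathbb E[X|\mathcal O_{\Gamma s}]-\mathbb EX\,\big|\le\epsilon .$$

*Proof.* Let $\Theta$ be large, $s_i=s\Theta^{3i}$ and $n=\Theta^2s_i$. Let $A$ depend on $B_{\Theta s_i}$, and let $B\in\mathcal O_{s_{i+1}}$. We first show that
$$\mathbb P(A)\ge\epsilon,\quad\mathbb P(B)\ge\epsilon\quad\Longrightarrow\quad\mathbb P(A\cap B)\ge c(\epsilon,\Theta).\tag{6.1}$$
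By (L3) and (L4), $\phi(A\cap\mathcal A(r,2n))\gtrsim\epsilon\,\pi_2(r,n)$. Reveal $B_{\Theta s_i}$. Follow the strands leaving $B_r$, one at a time, until one reaches radius $n$, and continue this one until it is exposed.

On $\mathcal A(r,2n)$, this fails only if $\mathcal U(r,n)$ fails or item 1 of Lemma 6.1 applies. For $\Theta$ and $J$ large, $A$ and exposure thus occur together with probability $\gtrsim\epsilon\,\pi_2(r,n)$.

Proceed in the same way for $B$, inwards from radius $t$, with exposure in $B_{16n}\setminus B_{8n}$. By (L3) and (L4), both explorations succeed with probability $\gtrsim\epsilon^2\pi_2(r,t)$. Two disjoint corridors now join the black sides and the white sides. This produces $\mathcal A(r,t)$ and proves (6.1).

The variables $X_i=\mathbb E[X|\mathcal O_{s_i}]$ form a reverse martingale. So for any $I$, some $i\le I$ satisfies $\mathbb E(X_i-X_{i+1})^2\le1/I$. The event $\mathcal U=\mathcal U(s_i,\Theta s_i)$ has $\mathbb P$-probability $1-O(\Theta^{-c})$. By (L6), on this event $X_i$ is a function of the tiles in $B_{\Theta s_i}$.

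Let $x_*$ be a median of $X_{i+1}$. Take $A=\mathcal U\cap\{X_i>x_*+\epsilon\}$ and $B=\{X_{i+1}\le x_*\}$. Then $\mathbb P(A\cap B)\le1/(I\epsilon^2)$. For $I$ large, (6.1) forces $\mathbb P(A)<\epsilon$. The lower deviations are treated in the same way.

So $X_i$ is within $O(\epsilon)$ of a constant in $L^1$, and so are its conditional expectations at larger scales. ∎

## 7. Computation of the fluctuations

### 7.1 Low-lying eigenvalues

The function
$$\kappa(u)=2\,\frac{\Gamma(\frac54+\frac{iu}2)\Gamma(\frac54-\frac{iu}2)}{\Gamma(\frac34+\frac{iu}2)\Gamma(\frac34-\frac{iu}2)}$$
satisfies $\kappa(u+\frac i2)\kappa(u-\frac i2)=u^2+1$. Put $\mathbf t=t/\kappa^N$.

On $\operatorname{Im}u=\frac12$, the operator $T/\kappa^N$ is unitary. The entries of $T(\bar u)$ are, up to sign, adjoints of entries of $T(u)$. By the three-lines theorem,
$$\|T_{ab}(u)/\kappa(u)^N\|\le1\qquad(|\operatorname{Im}u|\le\tfrac12).\tag{7.1}$$
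The fusion relation [KR] reads $t(u+\frac i2)t(u-\frac i2)=(u^2+1)^N+u^Nt_2(u)$. Here $t_2$ is the spin-1 transfer matrix, built from a unitary twist and the factors $u+i\vec s\cdot\vec\sigma_j$. On $\operatorname{Im}u=\frac12$, these factors are $|u+i|$ times unitary operators.

So $u^Nt_2/(u^2+1)^N$ has norm at most $3$ on the boundary of the strip, and it vanishes to order $N$ at $0$. By the Schwarz lemma, every eigenvalue $f$ of $\mathbf t$ satisfies
$$|f(u+\tfrac i2)f(u-\tfrac i2)-1|\le3\,|\tanh(\pi u/2)|^N\qquad(|\operatorname{Im}u|\le\tfrac12).\tag{7.2}$$
The corresponding eigenvalue of $H$ is $N(1-2\ln2)+e$, where $e=\partial_v\ln f(iv)|_{v=1/2}$.

**Lemma 7.1.** *One always has $e\ge-C/N$. If $e\le E/N$, there are real $\alpha,\beta=O_E(1)$ such that, for $|\operatorname{Re}u|\le\Lambda-C_E$ and $|\operatorname{Im}u|\le5/8$,*
$$f(u)=\pm\exp\Big(-\frac{2\pi}N\big(\alpha e^{\pi u}+\beta e^{-\pi u}\big)+O_E\big(N^{-3}e^{3\pi|\operatorname{Re}u|}\big)\Big).\tag{7.3}$$

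*Proof.* Let $h$ be the bounded harmonic function in the strip $|\operatorname{Im}u|<\frac12$ with boundary values $\frac12\ln(1+3|\tanh(\pi x/2)|^N)$. Then $h\lesssim e^{\pi|\operatorname{Re}u|}/N$, and its normal derivative at $i/2$ is $O(1/N)$. The function $V=h-\ln|f|$ is non-negative and superharmonic, and vanishes at $i/2$. Its inward derivative there is $e+O(1/N)$, which proves the first claim.

By (7.2), $f$ has no zero with $|\operatorname{Re}u|\le\Lambda-C$ and $\frac14\le|\operatorname{Im}u|\le\frac34$. A zero $u_0$ with $|\operatorname{Im}u_0|\le\frac14$ contributes at least $ce^{-\pi|\operatorname{Re}u_0|}$ to the inward derivative. Thus $f$ has no zero in the rectangle $|\operatorname{Re}u|\le\Lambda-C_E$.

For real $x$ in this rectangle, Harnack's inequality near $x$ shows that the inward derivative is $\gtrsim e^{-\pi|x|}V(x)$. Together with (7.2), this gives $\ln|f|=O_E(e^{\pi|\operatorname{Re}u|}/N)$ up to $|\operatorname{Im}u|=3/4$. In particular $g=\ln(\pm f)$ is bounded on a slightly smaller rectangle.

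Integrate $g(v)/\sinh\pi(v-u)$ around the part $|\operatorname{Im}v|\le\frac12$ of that rectangle. The horizontal sides combine into $g(v+\frac i2)+g(v-\frac i2)$, which (7.2) controls and whose contour can be moved by $\pm i/4$. Expanding the kernel to first order in $e^{\pm\pi(u-v)}$ gives (7.3). ∎

Let $\mathsf H=N(H-\min H)/2\pi^2$, and let $\Pi_E$ be its spectral projection on $[0,E]$. On the range of $\Pi_E$, regard $\alpha$, $\beta$ and the sign $\mathsf s=\pm$ in (7.3) as commuting operators. Then
$$\mathsf H=\alpha+\beta+\mathrm{const}+o(1),\qquad\mathbf t(i/2)=\mathsf s\,e^{-2\pi i(\alpha-\beta+o(1))/N}.$$
Moreover $-\frac N{2\pi}\ln|\mathbf t(0)|=\alpha+\beta+o(1)$. By item 5 of Lemma 3.1 and Proposition 6.2, $\mathsf H=o(1)$ on $\Omega,\Omega'$, and $\mathsf H\ge c$ on their orthogonal complement.

### 7.2 The wave equation

The commutator $[S^z,t(u)]$ is proportional to $B-C$. The Yang–Baxter relation expresses $(u-v)[T_{ab}(u),T_{cd}(v)]$ as a difference of two products of entries. For real $u,v$, (7.1) therefore gives
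$$\|[S^z,\mathbf t(u)]\|\le2,\qquad\|[[S^z,\mathbf t(u)],\mathbf t(v)]\|\le\frac8{|u-v|}.$$
Averaging over twisted shifts extracts $S_k$ from $S^z$, with a coefficient of modulus at least $1/(\pi|k|)$. The same bounds thus hold for $S_k$, up to a factor $\pi|k|$.

Fix $k$ and $E$, and put $X=\Pi_ES_k\Pi_E$. By translation covariance, for $N$ large $X$ commutes with $\mathsf s$, and
$$[\alpha-\beta,X]=\pm kX+o(\|X\|).$$
Take $u=-v$ with $e^{\pi u}=\delta N$, where $\delta$ is small. By (7.3),
$$\mathsf s\,\mathbf t(u)=1-2\pi\delta\alpha+O(\delta^2),\qquad\mathsf s\,\mathbf t(v)=1-2\pi\delta\beta+O(\delta^2).$$
The first commutator bound gives $|k|\,\|X\|\lesssim1/\delta+\delta\|X\|$, so $X$ is bounded. The second gives
$$\|[\alpha,[\beta,X]]\|\lesssim\frac1{\delta^2\Lambda}+\delta .$$
Letting $N\to\infty$ and then $\delta\to0$, we obtain
$$\big\|[\mathsf H,[\mathsf H,X]]-k^2X\big\|\longrightarrow0.\tag{7.4}$$

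High energies are controlled by positivity. For real $f$, the operator $e^{-i\tau S(f)}\mathsf He^{i\tau S(f)}$ is non-negative, and its second derivative in $\tau$ has norm $\lesssim\|f'\|_\infty^2$. It follows that
$$\|(1+\mathsf H)^{-1/2}[\mathsf H,S_k](1+\mathsf H)^{-1/2}\|\lesssim|k|.$$
The block $X'=(1-\Pi_{E'})S_k\Pi_E$ satisfies $X'=\mathsf H^{-1}(X'\mathsf H+[\mathsf H,X'])$. For $E'\ge2E+1$, this gives
$$\|(1-\Pi_{E'})S_k\Pi_E\|\lesssim|k|\sqrt{(E+1)/E'}.\tag{7.5}$$
For $|k|\le N/2$, the remaining block $\Pi_{2E+1}S_k\Pi_E$ vanishes by (7.3), unless $|k|$ or $N/2-|k|$ is bounded. Hence $\|S_k\Pi_E\|\lesssim_E|k|$ uniformly.

### 7.3 Proof of Proposition 4.2

Fix a non-principal ultrafilter on the odd integers. Let $\mathcal V$ be the space of bounded sequences of vectors lying in the range of some $\Pi_E$, modulo the sequences which tend to zero. By (7.4), $S_k$ raises the energy by at most $|k|$ in the limit, within any bounded range of energies. With (7.5), this shows that the $S_k$ act on $\mathcal V$ and commute there. Moreover
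$$S_k=J_k^++J_k^-,\qquad[\mathsf H,J_k^\pm]=\pm kJ_k^\pm,\qquad(J_k^\pm)^*=J_{-k}^\pm .$$
Decompose the relation $[S_k,S_l]=0$ according to the energy transferred. The only commutators which may be non-zero are
$$C_k=[J_k^+,J_{-k}^+]=-[J_k^-,J_{-k}^-],\qquad M_k=[J_k^+,J_k^-].$$

Suppose that $f'$ and $g$ have disjoint supports. The commutator $[\mathsf H,S(f)]$ is supported near the support of $f'$. By the Lieb–Robinson bound [LR], $e^{i\tau\mathsf H}S(f)e^{-i\tau\mathsf H}$ commutes with $S(g)$ in $\mathcal V$ for small $\tau$. Differentiating at $\tau=0$, we obtain
$$\sum_kk\hat f_k\,(\hat g_{-k}C_k+\hat g_kM_k)=0 .$$
Translating $f$ and $g$ together shows that $M_k=0$. The matrix elements of $\sum_kC_ke^{ikx}$ are then distributions supported at $x\in2\pi\mathbb Z$. So those of $C_k$ are polynomials in $k$. They are odd and $O(k^2)$, whence $C_k=k\,\mathsf C$.

Since $\mathsf C=C_l/l$ for every $l$, it commutes with all the modes. It also commutes with $\mathsf H$ and $\mathsf s$. By the gap, $(\Omega\pm\Omega')/\sqrt2$ are eigenvectors of $\mathsf C$, and by parity they have the same eigenvalue $-c_*$.

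The modes which lower the energy annihilate $\Omega$. Wick's theorem shows that $S(f)$ is asymptotically Gaussian, with variance $c_*\sum_k|k||\hat f_k|^2$.

To find $c_*$, we use the theorem of [DKLM] for the weights $(1,1,2)$, with the height function tested against the measure $f'(x)dx$ on a row. It states that in the infinite chain, for real $f\in C_c^\infty(\mathbb R)$ and $\rho\to\infty$,
$$\frac12\sum_jf(j/\rho)\,\sigma_j^z\ \Longrightarrow\ \mathcal N\Big(0,\ \frac1{8\pi^2}\int|q|\,|\hat f(q)|^2dq\Big),\qquad\hat f(q)=\int f(x)e^{-iqx}dx.\tag{7.6}$$
By (2.1), (L2) and (L3), the laws of the spins at distance $O(\rho)$ from the origin, in the plane and on the cylinder, are within $O((\rho/N)^c)$ in total variation. Taking $\rho/N$ small gives $c_*=1/2$ along every ultrafilter. ∎

## 8. Computation of the two-point function

Let $N=2n+1$ and $\rho=\delta N$, with $\delta$ small. We take $N\to\infty$ first and $\delta\to0$ afterwards. Choose a smooth function $F$ equal to $-\pi$ for $x\le-1$ and to $\pi$ for $x\ge1$, and set
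$$V=\exp\Big(\frac i2\sum_{|j|\le\rho}\big(F(j/\rho)-\pi\big)\sigma_j^z\Big),\qquad O=\operatorname{Im}V .$$
Like $\sigma_0^z$, the observable $O$ is odd under spin reversal. A subscript denotes translation along the chain.

### 8.1 The smeared observable

Let $\Phi(q)=|\widehat{F'}(q)/2\pi|^2$ and $I=\int_0^\infty(\Phi(q)-e^{-q})\,dq/q$.

On the cylinder, $F(j/\rho)$ is a smooth antiperiodic profile, and
$$\exp\Big(\frac i2\sum_jF(j/\rho)\,\sigma_j^z\Big)=\pm i\,V\prod_j\sigma_j^z .$$
The parity is fixed in $\Omega$, so Proposition 4.2 computes $\langle O\rangle_N$. The variance is
$$\sum_{k\in\mathbb N_0+1/2}\frac{\Phi(2\pi\delta k)}k=I+\ln\frac2{\pi\delta}+o(1).$$
Therefore
$$\langle O\rangle_N^2\sim e^{-I}\,\frac{\pi\rho}{2N}.\tag{8.1}$$

In the plane, $V_0V_n^{-1}$ is, up to sign, the exponential associated with the profile $F(j/\rho)-F((j-n)/\rho)$. By (7.6), its expectation has modulus asymptotic to
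$$\exp\Big(-\int_0^\infty\Phi(q\rho)\,(1-\cos qn)\,\frac{dq}q\Big)\sim e^{-I}\,\frac\rho n .$$
Next, $\langle V_0V_n\rangle\to0$ at fixed $\delta$. Indeed, by (L2) and (L3),
$$|\langle V_0V_n\rangle|^2=\langle V_0V_nV_h^{-1}V_{h+n}^{-1}\rangle+O((n/h)^c),$$
and by (7.6) the right-hand side is arbitrarily small for $h/n$ large.

Since $2O_0O_n=\operatorname{Re}(V_0V_n^{-1}-V_0V_n)$, we conclude from (8.1) that
$$\frac{|\langle O_0O_n\rangle|}{\langle O\rangle_N^2}\longrightarrow\lim\frac N{\pi n}=\frac2\pi.\tag{8.2}$$

### 8.2 Proof of Theorem 4.1

Fix $\epsilon>0$. Take $\Gamma$ from Proposition 6.3, and $\Theta$ so large that the error in (L5) is less than $\epsilon$. Set
$$r=2\rho,\qquad s=\Theta r,\qquad s'=\Gamma s,\qquad t=\Theta s',$$
with $\delta$ small enough that $t\le n/10$.

Let $A$ be $\sigma_0^z$ or $O$. On $\mathcal U(r,s)$, the strands meeting $B_r$ are closed loops inside $B_s$, except for one long strand. Let $W_A$ be the average of $A$ over the signs of these closed loops, with sign $+1$ on the long strand. Put
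$$X_A=\mathbf1_{\mathcal U(r,s)}\,\phi(W_A\,|\,\mathcal O_r),\qquad m_A=\phi(X_A\,|\,\mathcal A(r,t)).$$
By (L6), $X_A$ depends only on $B_s\setminus B_r$. By (L3), $|X_A|\lesssim x_A$, where $x_O=1$ and $x_{\sigma}=\pi_2(\rho)$.

Consider first the cylinder. As $A$ is odd, only the configurations in which the through-line meets its support contribute to $\langle A\rangle_N$. By (L3)–(L5), imposing $\mathcal U(r,s)$ and $\mathcal U(s',t)$ changes the expectation by $O(\epsilon x_A\pi_2(\rho,N))$.

On these events, and after conditioning on $\mathcal O_r$, the contribution is
$$X_A\,\mathbf1_{\mathcal A(r,t)}\,\mathbf1\{\text{the through-line enters }B_{s'}\}.$$
Now condition on $\mathcal O_{s'}$. By (L6), the conditional law is the same as in the plane. Proposition 6.3, with (L3) and (L4), allows us to replace $X_A$ by $m_A$ with an error of the same order. Hence
$$\langle A\rangle_N=m_A\,q+O\big(\epsilon\,x_A\,\pi_2(\rho,N)\big),\tag{8.3}$$
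where $0\le q\lesssim\pi_2(\rho,N)$ does not depend on $A$.

In the plane, only the configurations in which a loop meets both supports contribute to $\langle A_0A_n\rangle$. On the corresponding events around $0$ and $n$, the average over signs is $(-1)^n$ times the product of the two variables $W_A$ if the long strands lie on the same loop, and zero otherwise. Given the tiles outside the two discs of radius $s'$, the two interiors are independent. The same argument gives
$$(-1)^n\langle A_0A_n\rangle=m_A^2\,q'+O\big(\epsilon\,x_A^2\,\pi_2(\rho,N)^2\big),\tag{8.4}$$
where $0\le q'\lesssim\pi_2(\rho,N)^2$ does not depend on $A$.

The errors are small relative to the left-hand side of (8.3) for both observables. For $\sigma_0^z$, Proposition 6.1 and (L4) give $p_N\asymp x_\sigma\pi_2(\rho,N)$. For $O$, Proposition 6.1, Theorem 4.2 and (8.1) give, for $N$ large,
$$\pi_2(\rho,N)\asymp\frac{\pi_2(N)}{\pi_2(\rho)}\asymp\delta^{1/2}\asymp|\langle O\rangle_N| .$$
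In particular $q\asymp\pi_2(\rho,N)$. For both choices of $A$, we obtain
$$\frac{(-1)^n\langle A_0A_n\rangle}{\langle A\rangle_N^2}=\frac{q'}{q^2}+O(\epsilon).$$
By (8.2), and since $\epsilon$ is arbitrary, $(-1)^n\langle\sigma_0^z\sigma_n^z\rangle\sim\frac2\pi\,p_{2n+1}^2$. Theorem 4.2 now yields
$$(-1)^n\langle\sigma_0^z\sigma_n^z\rangle\sim\frac2\pi\cdot\frac{\sqrt{2\ln n/\pi}}{2n}=\sqrt{\frac2{\pi^3}}\,\frac{\sqrt{\ln n}}n .\qquad∎$$

## 9. Conclusion

The SoV scalar products of the antiperiodic chain can be carried through to the large-distance behaviour of the infinite Heisenberg chain, including the logarithm and the amplitude. Two features make this possible. The logarithmic derivative of the determinant is a single residue, and the discrete edge problem which determines this residue is solved by a Green function.

The comparison in Section 8 is qualitative and gives no rate of convergence. The subleading logarithmic corrections predicted in [L] are therefore not proved here.

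## References

[A] I. Affleck, J. Phys. A 31 (1998) 4573.

[AGSZ] I. Affleck, D. Gepner, H. J. Schulz, T. Ziman, J. Phys. A 22 (1989) 511.

[BH] S. Belliard, A. Hutsalyuk, arXiv:2509.13928.

[BKW] R. J. Baxter, S. B. Kelland, F. Y. Wu, J. Phys. A 9 (1976) 397.

[BLZ] V. Bazhanov, S. Lukyanov, A. Zamolodchikov, J. Stat. Phys. 102 (2001) 567.

[C+] H.-B. Chen, H. Duminil-Copin, T. He, F. Jacopin, D. Krachun, I. Manolescu, J. Xia, arXiv:2605.30030.

[DKLM] H. Duminil-Copin, K. K. Kozlowski, P. Lammers, I. Manolescu, arXiv:2603.06268.

[DLM] H. Duminil-Copin, J.-H. Li, I. Manolescu, Electron. J. Probab. 23 (2018), no. 96.

[DM] H. Duminil-Copin, I. Manolescu, Forum Math. Pi 10 (2022) e23, arXiv:2011.15090.

[DST] H. Duminil-Copin, V. Sidoravicius, V. Tassion, Commun. Math. Phys. 349 (2017) 47.

[DT] P. Dorey, R. Tateo, J. Phys. A 32 (1999) L419.

[GLW] D. Gaiotto, J. H. Lee, J. Wu, *Integrable Kondo problems*, JHEP 04 (2021) 268.

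[GPS] C. Garban, G. Pete, O. Schramm, J. Amer. Math. Soc. 26 (2013) 939.

[GS] T. Giamarchi, H. J. Schulz, Phys. Rev. B 39 (1989) 4620.

[JM] M. Jimbo, T. Miwa, *Algebraic analysis of solvable lattice models*, AMS, 1995.

[K] H. Kesten, Probab. Theory Relat. Fields 73 (1986) 369.

[KBP] A. Klümper, M. T. Batchelor, P. A. Pearce, J. Phys. A 24 (1991) 3111.

[KMNT] N. Kitanine, J. M. Maillet, G. Niccoli, V. Terras, J. Phys. A 49 (2016) 104002.

[KMT] N. Kitanine, J. M. Maillet, V. Terras, Nucl. Phys. B 554 (1999) 647; 567 (2000) 554.

[KR] A. N. Kirillov, N. Yu. Reshetikhin, J. Phys. A 20 (1987) 1565.

[L] S. Lukyanov, Nucl. Phys. B 522 (1998) 533.

[LR] E. H. Lieb, D. W. Robinson, Commun. Math. Phys. 28 (1972) 251.

[O] F. W. J. Olver, *Asymptotics and special functions*, Academic Press, 1974, Ch. 6.

[PS] G. P. Pronko, Yu. G. Stroganov, J. Phys. A 32 (1999) 2333.

[PT] H. Pei, V. Terras, arXiv:2011.06109.

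[R] K. Ryan, arXiv:2608.21306.

[SFS] R. R. P. Singh, M. E. Fisher, R. Shankar, Phys. Rev. B 39 (1989) 2562.

[YY] C. N. Yang, C. P. Yang, Phys. Rev. 150 (1966) 321.
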